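\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\uc}{\operatorname{uc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newcommand{\WW}{\mathcal W}
\newcommand{\End}{\mathcal End(\mathcal E)}

\begin{document}

\title[Ulrich complexity beyond the spinor bound]{The Ulrich complexity of hypersurfaces beyond the spinor bound}
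\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Matrix factorization, Ulrich bundle, Ulrich complexity, cubic hypersurface, supernatural bundle}

\begin{abstract}
We show that an Ulrich bundle on a smooth hypersurface of dimension $n\ge3$ and degree $d\ge 3$ has rank at least $c_d\,n^{1/4-1/(2d)}\,2^{n/2}$, with $c_d>0$. It therefore exceeds the rank of a spinor bundle, the minimum predicted by Buchweitz, Greuel and Schreyer, by an unbounded factor. On a general complex hypersurface of even dimension $n\ge4$ and any degree $d\ge3$, the rank is at least $2^{n/2}$. As an application, general cubic sixfolds and sevenfolds have Ulrich complexity $9$, and a general cubic eightfold has no Ulrich bundle of rank $9$. This answers a question of Kim and Schreyer.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a form of degree $d\ge2$ in a polynomial ring $S$. Following Eisenbud \cite{Eis80}, two square matrices $A,B$ over $S$ with $AB=BA=f\cdot Id$ are said to form a matrix factorization of $f$. The cokernels of such matrices $A$ are the maximal Cohen--Macaulay modules over $S/(f)$. When $X=V(f)\subset\PP^{n+1}$ is smooth, the graded ones define the arithmetically Cohen--Macaulay (ACM) bundles on $X$.

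The case in which $A$ has linear entries is of special interest, since then $\det A$ is a power of $f$ up to a constant. The cokernel is an \emph{Ulrich bundle} \cite{ESW03}, and its rank is the exponent of that power. Every hypersurface has an Ulrich sheaf, by Backelin and Herzog \cite{BH87}. The least rank which occurs is the \emph{Ulrich complexity} $\uc(X)$ of Bl\"aser, Eisenbud and Schreyer \cite{BES17}. For a smooth quadric it equals $2^{\lfloor (n-1)/2\rfloor}$, the rank of a spinor bundle \cite{BEH87}.

Buchweitz, Greuel and Schreyer conjectured that, in any degree, no non-split ACM bundle has smaller rank than this \cite{BGS87}. Ravindra and Tripathi proposed twice that number for a general hypersurface of high degree \cite{RT19}. For Ulrich bundles, a count of parameters settles general hypersurfaces whose degree is very large compared with $n$, so the difficulty lies in fixed degree and in special hypersurfaces. The bound $\uc(X)\ge\sqrt{n+2}-1$ of \cite{BES17} was improved to a linear one by Lopez, Raychaudhury and Takahashi \cite{LRT26}. Very recently, Dhillon, Ramanathan and Visscher \cite{DRV26} found a $K$-theoretic divisibility condition. In characteristic $0$ and for even $d$, it gives the spinor bound for Ulrich bundles, and twice that bound on a very general hypersurface of even degree $d\geq4$ and even dimension $n\ge4$. For odd $d$ the condition can be much weaker; for cubics it gives about $3^{n/4}$.

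Let us recall what is known for a general complex cubic. Its Ulrich complexity is $1$ in dimension at most $2$, it is $2$ in dimension $3$ \cite{Bea00}, and it is $6$ in dimension $4$ \cite{KS20,FK22}. Manivel obtained Ulrich bundles of rank $9$ up to dimension $7$ by restriction from the Cartan cubic \cite{Man19}, and Kim and Schreyer computed their presentation matrices \cite{KS20}. They expected $9$ to be the Ulrich complexity of general cubics of small dimension, and they left open whether this rank also occurs on a general cubic eightfold.

It is thus natural to ask whether a hypersurface of degree at least $3$ can do as well as a quadric. We show that in large dimension it cannot, even up to a constant factor. For $\nu\ge1$, put
\begin{equation}\label{eq:b}
b_\nu(d)=\frac2d\sum_{i=0}^{d-1}\ \prod_{j=1}^{\nu}\frac{2j+1}{2j}\cdot\frac{(jd-i-1)(jd-i)}{j^2d^2-1}.
\end{equation}
One has $b_\nu(2)=1$ for all $\nu$. For fixed $d\ge3$, the number $b_\nu(d)$ grows at least like a constant times $\nu^{1/2-1/d}$.

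\begin{thm}\label{thm:A}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\ge2$ and dimension $n\ge3$ over an algebraically closed field, and let $\nu=\lfloor (n-1)/2\rfloor$. Then
\[
\uc(X)\ \ge\ 2^{\nu}\sqrt{b_\nu(d)}.
\]
\end{thm}

\begin{thm}\label{thm:B}
Let $X\subset\PP^{n+1}$ be a general complex hypersurface of degree $d\ge3$ and even dimension $n=2\nu\geq2$, with $(n,d)\neq(2,3)$. Then
\[
\uc(X)\ \ge\ 2^{\nu}\sqrt{b_\nu(d)}.
\]
\end{thm}

Elementary estimates of $b_\nu(d)$ give the following consequences.

\begin{cor}\label{cor:main}
Let $d\ge3$ and $n\ge3$.
\begin{enumerate}
\item Every smooth hypersurface $X$ of degree $d$ and dimension $n$ satisfies $\uc(X)\ge2^{\lfloor(n-1)/2\rfloor}$, and the inequality is strict if $n\ge9$.
\item There are a constant $c_d>0$ and an absolute constant $c>0$ such that every such $X$ satisfies
\[
\uc(X)\ge c_d\,n^{\frac14-\frac1{2d}}\,2^{n/2}\qquad\text{and}\qquad \uc(X)\ge c\,n^{\frac1{12}}\,2^{n/2}.
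\]
In particular, there is an $n_0$, independent of $d$, such that $\uc(X)\ge2^{\lfloor(n+1)/2\rfloor}$ whenever $n\ge n_0$.
\item If $n$ is even and $X$ is a general complex hypersurface, then $\uc(X)\ge2^{n/2}$, and the inequality is strict if $n\ge8$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:cubic}
A general complex cubic of dimension $6$ or $7$ has Ulrich complexity $9$. A general complex cubic eightfold has Ulrich complexity at least $18$.
\end{cor}

So for Ulrich bundles of degree $d\geq3$ hypersurfaces, the bound of Ravindra and Tripathi needs neither generality nor high degree once $n$ is large. We do not prove the Buchweitz--Greuel--Schreyer conjecture for arbitrary ACM bundles: the linearity of $A$ is used throughout. Also, the gain over the spinor bound is only polynomial in $n$, and the $n_0$ that we obtain is very large.

The proof tensors $\End$ with a bundle $\UU$ chosen so that the product has no higher cohomology. Its Euler characteristic is then a number of sections, and the identity of $\EE$ supplies many of them. Serre duality doubles this count. The bundle $\UU$ comes from the supernatural bundles of Eisenbud and Schreyer \cite{ES09}, and pairing such bundles with a free complex is the basic device of Boij--S\"oderberg theory \cite{ES09,EE17}. The extension class used in the duality step, and its behaviour under deformation, go back to Mohan Kumar, Rao and Ravindra \cite{MRR07}.

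The paper is organized as follows. In Section \ref{sec:prelim}, we collect facts on Ulrich bundles and supernatural bundles, and we isolate two conditions under which our argument works. In Section \ref{sec:main}, we count sections, prove the theorems, and apply them to cubics. The estimates of $b_\nu(d)$ are in the appendix.

\section{Preliminaries}\label{sec:prelim}

We work over an algebraically closed field $k$ of any characteristic, unless we say that $k=\mathbb C$.

\begin{notation}
We fix the following notation.
\[
\begin{array}{rl}
S=k[x_0,\dots,x_{n+1}] & \text{the coordinate ring of }\PP^{n+1},\ n\ge2;\\
X=V(f) & \text{a smooth hypersurface of degree } d\ge2;\\
\pi:X\to\PP^n & \text{the projection from a point outside } X.
\end{array}
\]
Thus $\pi_*\OO_X=\bigoplus_{i=0}^{d-1}\OO_{\PP^n}(-i)$ and $\omega_X=\OO_X(d-n-2)$.
\end{notation}

\begin{defn}[See {\cite[Proposition 2.1]{ESW03}}]
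An \emph{Ulrich bundle} of rank $r\geq1$ on $X$ is a vector bundle $\EE$ with a resolution
\[
0\to\OO_{\PP^{n+1}}(-1)^{m}\xrightarrow{\ A\ }\OO_{\PP^{n+1}}^{m}\to\EE\to0,\qquad m=rd.
\]
Equivalently, $\pi_*\EE\simeq\OO_{\PP^n}^m$.
\end{defn}

The restriction of $\EE$ to a smooth hyperplane section is again an Ulrich bundle of rank $r$. The matrix $A$ belongs to a matrix factorization $(A,B)$ of $f$, which gives an exact sequence of vector bundles on $X$
\begin{equation}\label{eq:four}
0\to\EE(-d)\xrightarrow{\ B\ }\OO_X(-1)^m\xrightarrow{\ A\ }\OO_X^m\to\EE\to0 .
\end{equation}
We denote its class by
\[
\eta\in\Ext^2_X(\EE,\EE(-d))=H^2(X,\End(-d)).
\]
Applying $\mathcal Hom(-,\EE(-d))$ to \eqref{eq:four}, we get the exact sequence
\begin{equation}\label{eq:end}
0\to\End(-d)\to\EE(-d)^m\to\EE(1-d)^m\to\End\to0 .
\end{equation}
After tensoring \eqref{eq:end} with any vector bundle, the composite of its two connecting maps is, up to sign, the Yoneda product with $\eta$.

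The sequence \eqref{eq:end} nearly determines the Hilbert polynomial of $\End$. Consider the polynomial
\[
\delta_\EE(x)=\sum_{i=0}^{d-1}\chi\bigl(\End(-x-i)\bigr)-m^2\,\chi\bigl(\OO_{\PP^n}(1-d-x)\bigr).
\]
Since $\pi_*\EE\simeq\OO^m_{\PP^n}$, taking Euler characteristics in \eqref{eq:end} twisted by $-x$ gives $\delta_\EE(x)-\delta_\EE(x+1)=0$. Hence $\delta_\EE$ is a constant.

\begin{defn}
Let $n=2\nu$ be even. We call an Ulrich bundle $\EE$ on $X$ \emph{neutral} if
\[
\delta_\EE=0\qquad\text{and}\qquad \tr(\eta^\nu)=0\ \text{ in } H^n(X,\OO_X(-\nu d)).
\]
\end{defn}

There are two sources of neutral bundles, one for each of our theorems.

\begin{prop}\label{prop:section}
Let $X'$ be a smooth hypersurface of dimension $2\nu+1\ge3$, let $\EE'$ be an Ulrich bundle on $X'$, and let $X$ be a smooth hyperplane section. Then $\EE=\EE'|_X$ is neutral.
\end{prop}

\begin{proof}
The restriction sequences give $\delta_\EE(x)=\delta_{\EE'}(x)-\delta_{\EE'}(x+1)=0$. The sequence \eqref{eq:four} for $\EE'$ restricts to the one for $\EE$. So $\tr(\eta^\nu)$ is the restriction of a class in $H^{2\nu}(X',\OO_{X'}(-\nu d))$, and this group vanishes since $0<2\nu<\dim X'$.
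\end{proof}

For the second source we use the Noether--Lefschetz theorem in the following form \cite{Del73,CGGH83}. If $n=2\nu$ and $\nu(d-2)\ge2$, then every algebraic class in $H^*(X,\mathbb Q)$ on a very general complex hypersurface $X$ is a polynomial in the hyperplane class $h$. The numerical condition says exactly that $d\ge3$ and $(n,d)\ne(2,3)$.

\begin{prop}\label{prop:general}
Let $k=\mathbb C$, $n=2\nu$ and $\nu(d-2)\ge2$. Suppose that the smooth hypersurfaces of degree $d$ carrying an Ulrich bundle of rank $r$ are Zariski dense among all hypersurfaces of degree $d$. Then one of them carries a neutral Ulrich bundle of rank $r$.
\end{prop}

\begin{proof}
Let $\mathcal Y$ be the reduced affine variety of triples $(A,B,f)$ with $AB=BA=f\cdot Id_m$. Here $f\in S_d$, and the entries of $A$ and $B$ have degrees $1$ and $d-1$, respectively. By assumption, some component of $\mathcal Y$ dominates $S_d$. By generic smoothness, this component has a dense open subset on which the map to $S_d$ is smooth. Its image is open, so we may choose a point $(A,B,f)$ in it for which $X=V(f)$ is smooth and satisfies the conclusion of the Noether--Lefschetz theorem. We claim that $\EE=\coker A$ is neutral.

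Write $\ch(\EE)=\gamma(h)$ for a polynomial $\gamma$, and put $\sigma(h)=\sum_{i=0}^{d-1}e^{-ih}$. The Grothendieck--Riemann--Roch theorem for $\pi$, applied to $\OO_X$ and to $\EE$, gives
\[
\pi_*\td(X)=\sigma(h)\td(\PP^n),\qquad \gamma(h)\,\pi_*\td(X)=m\td(\PP^n).
\]
Thus $\gamma(h)\sigma(h)=m$ modulo $h^{n+1}$. Replacing $h$ by $-h$, we obtain $\ch(\EE^\vee)\sigma(h)=m\,e^{(1-d)h}$. It follows that
\[
\sum_{i=0}^{d-1}\ch\bigl(\End(-i)\bigr)=m\,\ch\bigl(\EE(1-d)\bigr),
\]
and hence $\delta_\EE=0$.

Now let $g\in S_d$. The differential of $\mathcal Y\to S_d$ is surjective at our point, so there are matrices $A',B'$ with $A'B+AB'=g\cdot Id_m$. Therefore the multiplication $g:\EE(-d)\to\EE$ factors as
\[
\EE(-d)\xrightarrow{\ B\ }\OO_X(-1)^m\xrightarrow{\ A'\ }\OO_X^m\to\EE .
\]
The push-out of the extension \eqref{eq:four} along its own first map $B$ is trivial. Hence $g\eta=0$, as in \cite{MRR07}, and so $g\cdot\tr(\eta^\nu)=0$. By Serre duality, $\tr(\eta^\nu)$ is a linear form on $H^0(\OO_X(\ell))$, where $\ell=(\nu+1)d-n-2$. We have shown that it vanishes on $S_d\cdot H^0(\OO_X(\ell-d))$. This is the whole space, because $\ell-d=\nu(d-2)-2\ge0$.
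\end{proof}

Finally, we recall the construction of supernatural bundles from \cite[Section 6]{ES09}. Let $u_1<\dots<u_n$ be integers. Let $\rho:(\PP^1)^n\to\PP^n$ be the finite flat map which multiplies binary linear forms, so that $\rho^*\OO(1)=\OO(1,\dots,1)$. Then
\[
\WW=\rho_*\OO(u_1-1,\dots,u_n-1)
\]
is a vector bundle on $\PP^n$, and the K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
H^*(\PP^n,\WW(-x))=\bigotimes_{i=1}^nH^*\bigl(\PP^1,\OO(u_i-1-x)\bigr).
\end{equation}
In particular, $\chi(\WW(-x))=\prod_i(u_i-x)$. The bundle $\WW(-x)$ has no cohomology if $x$ is one of the $u_i$. It has only $H^0$ if $x\le u_1$, and only $H^n$ if $x\ge u_n$.

\section{Bounding the rank}\label{sec:main}

Up to Theorem \ref{thm:neutral}, we assume that $n=2\nu\ge2$ and that $\EE$ is an Ulrich bundle of rank $r$ on $X$. Splicing twists of \eqref{eq:end} gives a periodic resolution of $\End$, and we let the $u_i$ be the first $n$ twists occurring in it:
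\[
(u_1,\dots,u_n)=(d-1,\ d,\ 2d-1,\ 2d,\ \dots,\ \nu d-1,\ \nu d).
\]
Let $\WW$ be the corresponding supernatural bundle, and put
\[
p(x)=\prod_{j=1}^\nu(jd-1-x)(jd-x),\qquad \UU=\pi^*\WW,\qquad \UU'=\UU^\vee\otimes\omega_X(\nu d).
\]

\begin{lem}\label{lem:sections}
We have $h^0(\UU)=h^0(\UU')=\sum_{i=0}^{d-1}p(i)$.
\end{lem}

\begin{proof}
Since $\pi_*\UU=\bigoplus_{i=0}^{d-1}\WW(-i)$ and $d-1=u_1$, the value of $h^0(\UU)$ follows from \eqref{eq:kunneth}. By Serre duality and \eqref{eq:kunneth},
\[
h^0(\UU')=h^n(\UU(-\nu d))=\sum_{i=0}^{d-1}p(\nu d+i).
\]
The reflection $x\mapsto(\nu+1)d-1-x$ permutes the $u_i$, and $p$ has even degree. Hence $p(\nu d+i)=p(d-1-i)$, and the two sums agree.
\end{proof}

\begin{lem}\label{lem:vanishing}
We have $H^q(\End\otimes\UU)=0$ for $q>0$, and the product with $\eta^\nu$ is an isomorphism
\[
H^0(\End\otimes\UU)\xrightarrow{\ \sim\ }H^n(\End\otimes\UU(-\nu d)).
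\]
\end{lem}

\begin{proof}
For $1\le j\le\nu$, tensor \eqref{eq:end} with $\UU(-(j-1)d)$. The direct images under $\pi$ of the two middle terms are sums of copies of $\WW(-jd)$ and of $\WW(1-jd)$, which have no cohomology. So the product with $\eta$ is an isomorphism
\[
H^q\bigl(\End\otimes\UU(-(j-1)d)\bigr)\xrightarrow{\ \sim\ }H^{q+2}\bigl(\End\otimes\UU(-jd)\bigr)
\]
for every $q$. Composing these maps gives $H^q(\End\otimes\UU)\simeq H^{q+n}(\End\otimes\UU(-\nu d))$. The last group is zero for $q>0$.
\end{proof}

The identity of $\EE$ embeds $H^0(\UU)$ in $H^0(\End\otimes\UU)$. Hence every Ulrich bundle satisfies
\begin{equation}\label{eq:weak}
\chi(\End\otimes\UU)\ge h^0(\UU).
\end{equation}
For a neutral bundle, these scalar sections fill at most half of the space.

\begin{prop}\label{prop:half}
If $\tr(\eta^\nu)=0$, then $\chi(\End\otimes\UU)\ge2h^0(\UU)$.
\end{prop}

\begin{proof}
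The trace form identifies $\End$ with its dual, in any characteristic. So $H^n(\End\otimes\UU(-\nu d))$ is Serre dual to $H^0(\End\otimes\UU')$. By Lemma \ref{lem:vanishing}, we get a perfect pairing
\[
H^0(\End\otimes\UU)\times H^0(\End\otimes\UU')\to H^n(X,\omega_X)=k .
\]
Let $s\in H^0(\UU)$ and $s'\in H^0(\UU')$, and let $\langle s,s'\rangle\in H^0(\omega_X(\nu d))$ be their contraction. Up to sign, the pairing of $id_\EE\otimes s$ with $id_\EE\otimes s'$ is $\langle s,s'\rangle\cdot\tr(\eta^\nu)=0$. Thus the subspaces $H^0(\UU)$ and $H^0(\UU')$ are orthogonal, and
\[
h^0(\End\otimes\UU)\ge h^0(\UU)+h^0(\UU').
\]
We conclude by Lemmas \ref{lem:sections} and \ref{lem:vanishing}.
\end{proof}

It remains to compute the Euler characteristic. It turns out to be given by a product formula.

\begin{prop}\label{prop:chi}
If $\delta_\EE=0$, then
\[
\chi(\End\otimes\UU)=r^2d\ \prod_{j=1}^\nu\frac{j\,(j^2d^2-1)}{2(2j+1)} .
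\]
\end{prop}

\begin{proof}
For $g\in\mathbb Q[x]$ there is a unique $q\in\mathbb Q[x]$ with $\sum_{i=0}^{d-1}q(x+i)=g(x)$. Define a linear form $\Lambda$ on $\mathbb Q[x]$ by $\Lambda(g)=q(0)$. Then $\Lambda(1)=1/d$. For any polynomial $\psi$, the choice $q(x)=\psi(x)-\psi(x+1)$ shows that
\begin{equation}\label{eq:telescope}
\Lambda\bigl(\psi(x)-\psi(x+d)\bigr)=\psi(0)-\psi(1).
\end{equation}

The class of $\WW$ in $K_0(\PP^n)$ is an integral combination of the classes of the $\OO(j)$. Hence $\delta_\EE=0$ implies
\[
\sum_{i=0}^{d-1}\chi\bigl(\End\otimes\UU(-x-i)\bigr)=m^2\chi\bigl(\WW(1-d-x)\bigr)=m^2p(x+d-1).
\]
In other words, $\chi(\End\otimes\UU)=m^2\Lambda(g_\nu)$, where
\[
g_j(x)=\prod_{l=0}^{j-1}(ld-x)(ld+1-x),\qquad g_0=1 .
\]

We compute $\Lambda(g_j)$ recursively. Fix $j\ge1$, and put $a=jd$ and $z=-d-x$. Then
\[
g_j(x)=(z+a)(z+a+1)\,g_{j-1}(x),\qquad g_j(x+d)=z(z+1)\,g_{j-1}(x).
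\]
We also have the identity
\[
(z+a)(z+a+1)(2z+1-a)-z(z+1)(2z+3a+1)=-a(a^2-1).
\]
Indeed, the left side has degree at most $2$ in $z$, and it takes the stated value at $z=0,-1,-a$. Now let $\psi(x)=(3a+1-2x)\,g_j(x)$. Since $3a+1-2x=(2z+1-a)+(4a+2d)$, the three formulas above give
\[
\psi(x)-\psi(x+d)=(4a+2d)\,g_j(x)-a(a^2-1)\,g_{j-1}(x).
\]
As $g_j$ vanishes at $0$ and $1$, so does $\psi$. Hence \eqref{eq:telescope} yields
\[
\Lambda(g_j)=\frac{j\,(j^2d^2-1)}{2(2j+1)}\,\Lambda(g_{j-1}).
\]
The formula follows, since $m^2\Lambda(g_0)=r^2d$.
\end{proof}

\begin{thm}\label{thm:neutral}
A neutral Ulrich bundle of rank $r$ on a smooth hypersurface of degree $d$ and dimension $2\nu$ satisfies $r^2\ge4^\nu b_\nu(d)$.
\end{thm}

\begin{proof}
Lemma \ref{lem:sections} and Propositions \ref{prop:half} and \ref{prop:chi} give
\[
r^2d\ \prod_{j=1}^\nu\frac{j\,(j^2d^2-1)}{2(2j+1)}\ \ge\ 2\sum_{i=0}^{d-1}\prod_{j=1}^\nu(jd-i-1)(jd-i).
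\]
By \eqref{eq:b}, this is the assertion.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $n\ge2\nu+1$. By Bertini's theorem, $X$ has a smooth linear section of dimension $2\nu+1$, which in turn has a smooth hyperplane section. An Ulrich bundle on $X$ restricts to a neutral one on the latter, by Proposition \ref{prop:section}. Now apply Theorem \ref{thm:neutral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $r^2<4^\nu b_\nu(d)$. By Proposition \ref{prop:general} and Theorem \ref{thm:neutral}, the smooth hypersurfaces with an Ulrich bundle of rank $r$ lie in a proper closed subset of the space of hypersurfaces. There are only finitely many such $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We use Lemma \ref{lem:estimates} of the appendix. For $\nu=1,2,3$, the number $4^\nu b_\nu(d)$ is at least $4$, $15$, $62$, respectively. For $\nu\ge4$, it is larger than $4^\nu$. So a positive integer $r$ with $r^2\ge4^\nu b_\nu(d)$ satisfies $r\ge2^\nu$, with strict inequality if $\nu\ge4$. This proves (1) and (3). Part (2) follows from Theorem \ref{thm:A} and Lemma \ref{lem:estimates}(3),(4).
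\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
The rank of an Ulrich bundle on a smooth complex cubic of dimension at least $5$ is divisible by $3$ \cite[Corollary 3.5]{DRV26}. On a general cubic, Corollary \ref{cor:main} shows that the rank is at least $8$ in dimensions $6$ and $7$, and at least $17$ in dimension $8$. Hence it is at least $9$ and $18$, respectively. Finally, a general cubic of dimension at most $7$ has an Ulrich bundle of rank $9$ \cite{Man19,KS20}.
\end{proof}

\begin{exmp}
Let us make the count explicit on a cubic eightfold. The $u_i$ are $2,3,5,6,8,9,11,12$, and
\[
h^0(\UU)=p(0)+p(1)=1710720+246400=1957120 .
\]
If $\delta_\EE=0$, then $\chi(\End\otimes\UU)=\frac{45760}{3}r^2$. For $r=9$ this equals $1235520$, which already contradicts \eqref{eq:weak}.

On the other hand, the smooth eightfolds which are linear sections of the Cartan cubic do carry Ulrich bundles of rank $9$ \cite{Man19}. These bundles must have $\delta_\EE\neq0$. By the Riemann--Roch computation in Proposition \ref{prop:general} and the Lefschetz hyperplane theorem, their class $\ch_4(\EE)$ is not a multiple of $h^4$. Thus Manivel's eightfolds carry an extra algebraic class, as Pfaffian cubic fourfolds do.
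\end{exmp}

\begin{rem}
Theorem \ref{thm:A} is an equality for quadrics of every dimension $n\geq3$, since $b_\nu(2)=1$. It is also an equality for smooth linear Pfaffian threefolds of every degree, since $b_1(d)=1$. So the separation between quadrics and the other degrees appears only in higher dimension. Corollary \ref{cor:main}(1) says that from dimension $9$ on, quadrics are the only hypersurfaces of degree at least $2$ which attain the spinor bound.
\end{rem}

\begin{rem}
Let $f$ be a form of degree $d$ whose singular locus has codimension $s\ge5$ in affine space. A general linear section of $V(f)$ of dimension $s-2$ is smooth, and a linear matrix factorization of $f$ restricts to it. Hence Theorem \ref{thm:A} holds for Ulrich sheaves on $V(f)$ with $\nu=\lceil s/2\rceil-2$. For $d\ge3$, the ratio of $\uc(V(f))$ to the bound $2^{\lceil s/2\rceil-2}$ proposed in \cite{BES17} therefore tends to infinity with $s$, uniformly in $d$ and $f$.
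\end{rem}

The factor $b_\nu(d)$ reflects the unequal degrees $1$ and $d-1$ of the two matrices, and we do not expect it to be optimal.

\begin{ques}
Is there an $\varepsilon>0$ such that every smooth cubic of large dimension $n$ has Ulrich complexity at least $(\sqrt2+\varepsilon)^n$?
\end{ques}

\section{Appendix: estimates of \texorpdfstring{$b_\nu(d)$}{b(d)}}

We prove the numerical facts used in Section \ref{sec:main}.

\begin{lem}\label{lem:estimates}
Let $d\ge3$.
\begin{enumerate}
\item $b_1(d)=1$, $b_2(d)\ge\frac{31}{32}$ and $b_3(d)\ge\frac{53}{54}$.
\item $b_\nu(d)>1$ for $\nu\ge4$.
\item There is a constant $C_d>0$ with $b_\nu(d)\ge C_d\,\nu^{1/2-1/d}$ for all $\nu\geq1$.
\item $b_\nu(d)\ge\frac14\left(1+\frac\nu6\right)^{1/6}$ for all $\nu\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $e=1/d^2$ and $y_i=(2i+1)/(2d)$ for $0\le i\le d-1$. Write $\langle F\rangle=\frac1d\sum_iF(y_i)$ for the average of a function $F$ over these points. Then $b_\nu(d)=2\langle t_1\cdots t_\nu\rangle$, where
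\[
t_j(y)=\Bigl(1+\frac1{2j}\Bigr)\frac{(j-y)^2-e/4}{j^2-e}.
\]
Each $t_j$ is nonnegative and decreasing on the points $y_i$. Clearing denominators shows that
\begin{equation}\label{eq:t}
t_j(y)\ge\Bigl(1+\frac1{2j}\Bigr)\Bigl(1-\frac yj\Bigr)^2\qquad\text{for } 0\le y\le \frac j2 .
\end{equation}

Let $P_\nu(y)=\prod_{j=1}^\nu\bigl((j-y)^2-e/4\bigr)$. The usual formulas for sums of powers give
\begin{align*}
\langle P_1\rangle&=\tfrac13(1-e),\\
\langle P_2\rangle&=\tfrac1{30}(1-e)(31-4e),\\
\langle yP_2\rangle&=\tfrac1{60}(1-e)(13+8e),\\
\langle P_3\rangle&=\tfrac4{105}(1-e)(4-e)(53-2e),\\
\langle P_4\rangle&=\tfrac1{630}(1-e)(74023-32327e+3352e^2-48e^3).
\end{align*}
These can be checked quickly. By the Euler--Maclaurin formula for the midpoint rule, each left side is a polynomial in $e$ of degree at most $4$. So it suffices to compare the values for $d=1,2,3,4$ and the value at $e=0$, which is an integral over $[0,1]$. We obtain $b_1(d)=1$ and
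\begin{gather*}
b_2(d)=1-\frac{1-4e}{8(4-e)},\qquad b_3(d)=1-\frac{1-4e}{6(9-e)},\\
b_4(d)=1+\frac{5(1-4e)(59+17e-4e^2)}{128(4-e)(9-e)(16-e)} .
\end{gather*}
Since $0<e\le1/9$, this proves (1), and also (2) for $\nu=4$.

To finish (2), consider the weighted mean $\mu_\nu=\langle y\,t_1\cdots t_\nu\rangle/\langle t_1\cdots t_\nu\rangle$. As $t_\nu$ is decreasing, Chebyshev's sum inequality gives $\mu_\nu\le\mu_{\nu-1}$. So for $\nu\ge2$,
\[
\mu_\nu\le\mu_2=\frac{13+8e}{62-8e}\le\frac5{22}.
\]
For $\nu\ge5$, the inequality \eqref{eq:t} now gives
\[
\frac{b_\nu(d)}{b_{\nu-1}(d)}\ge\Bigl(1+\frac1{2\nu}\Bigr)\Bigl(1-\frac{2\mu_{\nu-1}}\nu\Bigr)\ge1+\frac{\nu-5}{22\nu^2}\ge1 .
\]

For (3), keep only the term $i=0$ in \eqref{eq:b}. This gives
\[
b_\nu(d)\ge\frac2d\prod_{j=1}^\nu\frac{j+1/2}{j+1/d}\ \sim\ \frac{2\,\Gamma(1+1/d)}{d\,\Gamma(3/2)}\ \nu^{1/2-1/d}\qquad(\nu\to\infty).
\]

For (4), note that $y_i\le1/6$ for $\lfloor(d+3)/6\rfloor\ge d/8$ values of $i$. For these points, \eqref{eq:t} gives
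\[
t_j(y_i)\ge1+\frac1{6j}-\frac5{36j^2}\ge1+\frac1{6(j+5)}\ge\Bigl(\frac{j+6}{j+5}\Bigr)^{1/6}.
\]
Multiplying over $1\le j\le\nu$ and summing over these $i$ proves (4).
\end{proof}

\end{document}
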